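# A TOPOLOGICAL PHASE TRANSITION FOR PARABOLIC S.P.D.E.'S WITH SINGULAR REPULSION

Claude

*Autonomous unpublished manuscript*

We study $N$ random strings in the plane, driven by space–time white noise, held in a harmonic trap and repelling each other through the potential $g|u^i-u^j|^{-2}$. For every $g>0$, the equilibrium measure has an analytic free energy and exponentially decaying correlations. We prove that the dynamics nevertheless has a phase transition at $g=4$. For $g<4$, the spectral gap is bounded below uniformly in the length of the strings. For $g\ge4$, the strings never meet, and if $N\ge3$ and one end is free, the relaxation time is at least exponential in the length. Uniqueness for the equation breaks down at the same value of $g$.

**1. Introduction.** Fix $N\ge2$ and $g>0$. The subject of this paper is the following system of stochastic partial differential equations (s.p.d.e.'s) for $N$ strings with values in the plane:

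$$(1.1)\qquad \frac{\partial u^i}{\partial t}=\frac12\frac{\partial^2u^i}{\partial x^2}-\frac12u^i+g\sum_{j\ne i}\frac{u^i-u^j}{|u^i-u^j|^4}+\frac{\partial^2W^i}{\partial t\,\partial x}.$$

Here $x\in[0,L]$ and the $W^i$ are independent planar Brownian sheets. The strings are pinned at distinct points at $x=0$, and are either pinned or free at $x=L$. The system is reversible for a Gibbs measure $\mu$, under which the graphs of the strings are disjoint and so form a braid. Our goal is to estimate the relaxation time $\tau$, that is, the inverse of the spectral gap, when $L$ is large.

The drift in (1.1) is the planar version of the one in

$$(1.2)\qquad \frac{\partial u}{\partial t}=\frac12\frac{\partial^2u}{\partial x^2}+\frac{(\delta-1)(\delta-3)}{8u^3}+\frac{\partial^2W}{\partial t\,\partial x},\qquad \delta>3,$$

whose invariant measure is the law of a Bessel bridge of dimension $\delta$ [22]. Dalang, Mueller and Zambotti [6] proved that the solution of (1.2) avoids $0$ if $\delta>6$ and can reach it if $\delta\le5$. They conjectured that the threshold is $6$, as it is for the dimension of a Gaussian string [15]. The drift of (1.2) is monotone, so this threshold has no bearing on uniqueness or on relaxation.

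In the plane, it governs both. Under $\mu$, the distance between two nearby strings behaves like a Bessel process of dimension $\delta=2+2\sqrt g$, so $\delta=6$ corresponds to $g=4$. Our main results state that, for $N\ge3$ strings with a free end,

$$(1.3)\qquad \sup_L\tau<\infty\quad\text{if }g<4,\qquad\qquad \tau\ge ce^{\lambda L}\quad\text{if }g\ge4,$$

where $\lambda>0$. If both ends are pinned, the first bound still holds, while for $g\ge4$ the braid is conserved and $\tau=\infty$.

This transition is invisible in equilibrium. For all $g>0$, the free energy is analytic and correlations decay exponentially, uniformly in the boundary conditions. For regular lattice systems, such spatial mixing implies a uniform spectral gap [20], and one-dimensional systems have such a gap at every coupling [23]. System (1.1) is one-dimensional and has nondegenerate additive noise, yet it obeys neither rule.

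We also show that (1.1) is well posed for almost every initial condition when $g\ge4$. For $1/4<g<4$ it has two different stationary solutions with pinned ends: one changes the braid and the other does not. Smoothing the potential selects the first. This recalls the equation $dX=\frac{\delta-1}{2X}dt+dB$ on the real line, for which uniqueness in law fails when $1<\delta<2$, because a solution may or may not cross $0$ [5].

Random strings go back to Funaki [9]; for their ergodic properties under curvature assumptions, see [4]. Slow relaxation caused by entanglement was predicted for star polymers by de Gennes [7], and for flux lines by Nelson and Seung [16] and Obukhov and Rubinstein [17]. For chains with a built-in constraint and one open end, the bottleneck created by a nonamenable group was identified in [10, 21]. Our proof of the second bound in (1.3) uses the same mechanism, together with an argument of Brooks [3].

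The first bound in (1.3) is the harder one. The potential is not convex, it is equally strong at all scales, and the density of $\mu$ vanishes on a set that disconnects the space of pinned paths. We prove a Poincaré inequality across this set by a blow-up argument. The scheme is modeled on the scaling proof of Schauder estimates [19]. Dyadic decompositions of loop spaces were used in [8], and the passage to long strings is the bisection method of [14].

**2. Main results.** We identify the plane with $\mathbb C$ and set $\nu:=\sqrt g$. For a pair $e=\{i<j\}$ and $y\in\mathbb C^N$, let

$$w_e(y):=\frac{y_i-y_j}{\sqrt2},\qquad d(y):=\min_e|w_e(y)|,\qquad V(y):=\frac{\nu^2}2\sum_e|w_e(y)|^{-2},$$

and let $\mathcal C:=\{y:d(y)>0\}$. The singular drift in (1.1) is $-\frac12\nabla V(u)$.

The boundary data are $a\in\mathcal C$ and $b\in\mathcal C\cup\{*\}$, where $b=*$ means a free (Neumann) end. Let $\mathbb W_{L,a,b}$ be the law of a Brownian bridge from $a$ to $b$ over $[0,L]$, or of a Brownian motion started at $a$ if $b=*$. Define probability measures by

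$$\gamma\propto\exp\Big(-\frac12\int_0^L|u|^2dx\Big)\mathbb W_{L,a,b},\qquad \mu=\mu_{L,a,b}\propto\exp\Big(-\int_0^LV(u)\,dx\Big)\gamma .$$

A path is *noncolliding* if it stays in $\mathcal C$. When $b\in\mathcal C$, the connected components of the set of noncolliding paths are the *braid classes*. There are infinitely many, and each has positive measure.

Let $\mathcal S$ be the set of functions $f(\langle u,h_1\rangle,\dots,\langle u,h_k\rangle)$, with $f\in C_b^\infty$ and $h_i$ bounded and measurable. With gradient and norm taken in $L^2(0,L)$, set

$$\mathcal E(F):=\frac12\int\|\nabla F\|^2d\mu,\qquad \tau=\tau(L,a,b):=\sup_{F\in\mathcal S}\frac{\operatorname{Var}_\mu F}{\mathcal E(F)}.$$

The form $\mathcal E$ is closable (see Section 5). The semigroup $P_t$ of its closure satisfies $\operatorname{Var}_\mu(P_tF)\le e^{-2t/\tau}\operatorname{Var}_\mu F$, and this rate is optimal.

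THEOREM 2.1. *If $N\ge2$ and $0<g<4$, then $\sup_{L,a,b}\tau(L,a,b)<\infty$.*

THEOREM 2.2. *The following statements hold.*

(a) *If $g\ge4$ and $b\in\mathcal C$, then every braid class is invariant and $\tau=\infty$.*

(b) *If $g\ge4$ and $N\ge3$, there is $\lambda=\lambda(N,g)>0$ such that, for each $a$, we have $\tau(L,a,*)\ge ce^{\lambda L}$ for some $c>0$ and all large $L$.*

(c) *For fixed $L$ and $a,b\in\mathcal C$, there is $c>0$ such that $\tau\ge c/(4-g)$ for $1\le g<4$.*

The next theorem relates $P_t$ to the equation. A *weak solution* of (1.1) is a jointly continuous adapted process with the prescribed values at the pinned ends and with $\nabla V(u)$ locally integrable. It must satisfy (1.1), for some $W$, when tested against smooth $h$ that vanish near the pinned ends and have $h'(L)=0$. Let $P_t^\epsilon$ be the semigroup of the classical equation in which $V$ is replaced by $V_\epsilon(y):=\sum_{i<j}g(\epsilon^2+|y_i-y_j|^2)^{-1}$.

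THEOREM 2.3. *The following statements hold.*

(a) *For all $g>0$ and all bounded $F$, $P_t^\epsilon F\to P_tF$ in $L^2(\mu)$ as $\epsilon\downarrow0$. Moreover, $P_t$ is the semigroup of a diffusion. If $g>1/4$, its stationary version is a weak solution of* (1.1).

(b) *If $g\ge4$, this solution is noncolliding at all times. For $\mu$-a.e. initial condition,* (1.1) *has a global strong solution, and it is pathwise unique.*

(c) *If $g<4$ and $b\in\mathcal C$, collisions occur a.s. If also $g>1/4$, there is a second stationary weak solution with marginal $\mu$, whose braid class at each fixed time is a.s. the initial one. In particular, uniqueness in law fails.*

Recall that the *maximal correlation* of two random elements is the supremum of the correlation coefficients of square-integrable functions of them.

PROPOSITION 2.4. *Let $Z_L:=\int\exp(-\int_0^L(V(u)+\frac12|u|^2)dx)\,d\mathbb W_{L,a,*}$.*

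(a) *The free energy $E_0:=-\lim L^{-1}\log Z_L$ is real analytic in $g\in(0,\infty)$.*

(b) *For each $g>0$ there is $\rho<1$ such that, for all $L,a,b$ and $x<x'$, the maximal correlation of $u|_{[0,x]}$ and $u|_{[x',L]}$ under $\mu$ is at most $\rho^{x'-x-2}$.*

These results locate the transition exactly and cover the critical value. The constant in Theorem 2.1 is not explicit, and we do not prove upper bounds matching Theorem 2.2(b) and (c). We conjecture that the rate $\lambda$ defined in (6.1) is exact when $N=3$, and that $(4-g)^{-1}$ is the true order in (c).

Section 3 contains estimates on the equilibrium measure and the proof of Proposition 2.4. Theorem 2.1 is proved in Section 4, Theorem 2.3 in Section 5 and Theorem 2.2 in Section 6.

**3. A Harnack inequality and decay of correlations.** In this section $g>0$ is arbitrary. Here and in Section 4, constants may depend on $N$ and $g$, but not on the boundary data unless we say so.

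We first remove the trap. Let $\pi=\pi_{T,y,z}\propto\exp(-\int_0^TV(u)dx)\,\mathbb W_{T,y,z}$. Since $V$ is homogeneous of degree $-2$, this family is invariant under Brownian scaling. Set

$$(3.1)\qquad u(x)=\cosh(L-x)\,B(\vartheta(x)),\qquad \vartheta(x):=\int_0^x\frac{dr}{\cosh^2(L-r)}=\frac{\sinh x}{\cosh L\,\cosh(L-x)}.$$

If $B$ is a Brownian motion started at $a/\cosh L$, then $u$ is a diffusion with drift $-\tanh(L-x)u$, so its law is $\gamma$ with $b=*$. Moreover, $\int_0^LV(u)=\int_0^{\vartheta(L)}V(B)$. Hence (3.1) maps $\pi_{\vartheta(L),a/\cosh L,b}$ to $\mu_{L,a,b}$ for $b=*$ and, by conditioning, for $b\in\mathcal C$.

Let $\Phi_t(y,z):=\int\exp(-\int_0^tV(u)dx)\,d\mathbb W_{t,y,z}$ and $\Phi:=\Phi_1$. These functions are symmetric and at most $1$. The bridge can be written as $(1-x/t)Y(tx/(t-x))$, where $Y$ is a Brownian motion started at $y$ with drift $z/t$. Therefore

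$$(3.2)\qquad \Phi_t(y,z)=\mathbb E\exp\Big(-\int_0^\infty V(Y(r))\,dr\Big),$$

and Brownian scaling gives

$$(3.3)\qquad \Phi_t(y,\sigma z)=\Phi(\sigma y/t,z),\qquad t,\sigma>0.$$

LEMMA 3.1. *For each $\eta>0$ there is $K_\eta$ such that*

$$\Phi(y,z)\le K_\eta e^{|z-z'|}\Phi(y,z')\qquad\text{whenever }y,z\in\mathcal C\text{ and }d(z')\ge\eta.$$

The proof is given at the end of the section. Since $y$ is unrestricted, (3.3) shows that every function $z\mapsto\Phi_t(y,\sigma z)$ satisfies the same inequality.

Let $0<x_1<\dots<x_k\le T$, with $x_k<T$ in the pinned case and $x_k=T$ in the free case. Put $Y_i:=u(x_i)/\sigma_i$, where $\sigma_i^2$ is the variance under $\mathbb W$ of a real coordinate of $u(x_i)$. Let $\bar Y$ and $q^0$ be the mean and density of $Y=(Y_i)$ under $\mathbb W$, and let $q$ be its density under $\pi$. Split the $Y_i$ into two nonempty groups $X,X'$, and set $\Pi f(X):=\mathbb E_\pi[f(X')\mid X]$. Norms are those of $L^2(\pi)$.

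LEMMA 3.2. *Suppose that the covariance of $Y$ under $\mathbb W$ is at least $\kappa I$. Then, with constants depending only on $N,g,k,\kappa$:*

(a) *$q(Y)\le Ce^{-c|Y-\bar Y|^2}$.*

(b) *For each $\epsilon>0$ there is $C_\epsilon$ such that $\mathbb E[(\Pi f)^2;|\Pi f|>C_\epsilon]\le\epsilon$ whenever $\|f\|\le1$.*

(c) *The maximal correlation of $X$ and $X'$ is at most some $\rho<1$.*

PROOF. Write $q=q^0\Theta$. The function $\Theta$ is a constant times a product of factors $\Phi_t$, and each $Y_i$ occurs in at most two of them. Changing one $Y_i$ at a time, we get

$$(3.4)\qquad \Theta(Y)\le C_\eta e^{C|Y-Y'|}\Theta(Y')\qquad\text{if }d(Y_i')\ge\eta\text{ for all }i\text{ with }Y_i'\ne Y_i.$$

Call a point $\eta$-*generic* if all its components satisfy $d\ge\eta$. As $\eta\to0$, the proportion of any unit ball that is not $\eta$-generic tends to $0$ uniformly. Average (3.4) over generic $Y'$ in the unit ball around $\bar Y$, and use $\int q^0\Theta=1$. This gives $\Theta(Y)\le Ce^{C|Y-\bar Y|}$, hence (a).

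The same argument with $X'$ fixed gives $q(\xi|\xi')\le Ce^{-c|\xi-m(\xi')|^2}$, where $m(\xi')$ is the conditional mean under $q^0$. Exchanging the two groups, and using the nondegeneracy of $q^0$,

$$q(\xi|\xi')\,q(\xi'|\xi)\le Ce^{-c|(\xi,\xi')-\bar Y|^2}.$$

For $\|f\|\le1$, the Cauchy–Schwarz inequality now yields

$$(3.5)\qquad \Pi f(\xi)^2q(\xi)\le\int q(\xi|\xi')\,q(\xi'|\xi)\,d\xi'\le Ce^{-c|\xi-\bar X|^2}.$$

Let $S$ and $S'$ be the sets of $\eta$-generic values of $X$ and $X'$ within distance $R$ of their Gaussian means. Integrating (3.4) against $q^0(Y)dY$ shows that $q\ge c(\eta,R)$ on $S\times S'$. By (3.5), we can choose $\eta$ and $R$ so that $\mathbb E[(\Pi f)^2;X\notin S]\le\epsilon$, and then $|\Pi f|\le C_\epsilon$ on $S$. This proves (b).

For (c), take $\epsilon=1/100$; the case $f=1$ gives $\pi(X\in S)\ge1/4$. Let $f$ be centered with norm $1$, and put

$$\theta:=1-\|\Pi f\|^2=\mathbb E(f(X')-\Pi f(X))^2.$$

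Let $\bar f$ be the Lebesgue average of $f$ over $S'$. The two bounds on $q$ give $\mathbb E[(\Pi f-\bar f)^2;X\in S]\le C\theta$. So $\Delta:=\|\Pi f-\bar f\mathbf 1_S\|\le\frac1{10}+\sqrt{C\theta}$. Since $\Pi f$ is centered, $\|\bar f\mathbf 1_S\|\le2\Delta$. Thus $\sqrt{1-\theta}\le3\Delta$, which bounds $\theta$ below. $\square$

COROLLARY 3.3. *There is $\rho<1$ such that, if $0<2x\le x'\le T/2$, the maximal correlation of $u|_{[0,x]}$ and $u|_{[x',T]}$ under $\pi$ is at most $\rho$.*

PROOF. Use the Markov property and Lemma 3.2(c), with the points $x,x'$, and also $T$ in the free case. Successive Gaussian correlations are at most $1/\sqrt2$, so $\kappa$ is universal. $\square$

For an interval $J$, let $\operatorname{Var}_J$ be the conditional variance given the path outside $J$. The conditional law on $J$ is again of the form $\pi$ (or $\mu$). It has a free end if $J$ contains one, and is pinned otherwise. Notice that $\mathbb E\operatorname{Var}_JF$ increases with $J$.

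If $u|_{[0,x]}$ and $u|_{[x',T]}$ have maximal correlation $r$, the sum of the two corresponding projections has norm at most $1+r$ on centered functions. Hence

$$(3.6)\qquad (1-r)\operatorname{Var}F\le\mathbb E\operatorname{Var}_{[0,x']}F+\mathbb E\operatorname{Var}_{[x,T]}F.$$

PROOF OF PROPOSITION 2.4. By (3.1), $\vartheta(x+1)\ge e\,\vartheta(x)$. So Corollary 3.3 applies to $u(x),u(x+1)$ whenever $x+1\le L-1$. Maximal correlation is submultiplicative along a Markov chain, and (b) follows.

For (a), let $H:=-\frac12\Delta+V+\frac12|y|^2$, defined as a form sum, and let $Q_t=e^{-tH}$ be its Feynman–Kac semigroup. The kernel of $Q_t$ is positive on $\mathcal C\times\mathcal C$ and is dominated by the Mehler kernel. Therefore $H$ has discrete spectrum and a simple lowest eigenvalue, with an eigenfunction $\phi_0>0$. Since $Z_L=Q_L1(a)$ and $Q_11\in L^2$, this eigenvalue is $E_0$, and $Z_L\asymp e^{-E_0L}$ for fixed $a$. The form domain does not depend on $g>0$, so the operators form an analytic family of type (B). Hence $E_0$ is analytic ([11], Chapter VII, Section 4). $\square$

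PROOF OF LEMMA 3.1. *Step* 1. We claim that

$$(3.7)\qquad \Phi(y,z)\ge c(\eta)>0\qquad\text{if }d(y),d(z)\ge\eta.$$

By (3.2), it suffices to show that each $\int_0^\infty|w_e(Y)|^{-2}dr$ is tight, uniformly in such $y,z$. After scaling, $w=w_e(Y)$ is a planar Brownian motion with unit drift, started at distance at least $\eta^2$ from $0$. Its Green function with pole at $0$ tends to infinity at $0$ and is bounded outside every neighborhood of $0$. So the probability that $w$ enters a small disc around $0$ is uniformly small. Projecting on the direction of the drift, we also have

$$\mathbb E\int_0^\infty(1\wedge|w|^{-2})\,dr\le\int_{\mathbb R}(1\wedge p^{-2})\,dp=4.$$

These two facts give (3.7).

*Step* 2. We may assume that $\eta$ is small. Let $K(y)$ be the best constant in the lemma for a given $y$. By (3.7), $K(2^ky)\le1/c(\eta)$ for large $k$. So it is enough to prove that

$$(3.8)\qquad K(y)\le\max(K(2y),C),$$

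with $C$ independent of $y$. Put $K:=K(2y)$ and $D:=|z-z'|$. Splitting the bridge at time $1/4$ and using (3.3),

$$(3.9)\qquad \Phi(y,z)=\int\varphi(\xi-p)\,\Phi(2y,\xi)\,\Phi(\tfrac23\xi,z)\,d\xi,\qquad p:=\tfrac32y+\tfrac12z,$$

where $\varphi$ is the centered Gaussian density with covariance $\frac34I$. Define $p'$ from $z'$ in the same way, so that $|p-p'|=D/2$.

Let $m$ be the infimum of $\Phi(2y,\cdot)$ over the $\eta$-generic points of the unit ball around $p'$. By (3.7) and (3.9), $\Phi(y,z')\ge cm$. By the definition of $K$, $\Phi(2y,\xi)\le Ke^{1+|\xi-p|+D/2}m$. Hence any set $E$ contributes to (3.9) at most

$$C_1I(E)\,Ke^{D/2}\,\Phi(y,z'),\qquad I(E):=\int_Ee^{|\xi-p|}\varphi(\xi-p)\,d\xi.$$

Taking $E=\mathbb C^N$, we get $\Phi(y,z)\le Ke^D\Phi(y,z')$ if $D\ge D_0$, for a constant $D_0$.

If $D<D_0$, take $E=\{|\xi-p|>R\}\cup\{d(\xi)<\eta'\}$, with $R$ and $\eta'$ such that $C_1I(E)\le1/2$ for all $p$. Outside $E$, we have $\varphi(\xi-p)\le C\varphi(\xi-p')$ and, by (3.7), $\Phi(\frac23\xi,z)\le1\le C\Phi(\frac23\xi,z')$. Therefore

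$$\Phi(y,z)\le(\tfrac12Ke^{D/2}+C_2)\,\Phi(y,z'),$$

where $C_2$ does not depend on $K$ or $y$. This proves (3.8). $\square$

**4. Proof of Theorem 2.1.** Throughout this section $\nu<2$. We first work with $\pi$ on $[0,1]$. Let $\mathcal D_k$ be the family of intervals in $[0,1]$ of length $2^{-k}$ with endpoints in $2^{-k-1}\mathbb Z$. Set

$$\mathcal I(F):=\mathbb E_\pi\|\nabla F\|^2,\qquad v_k(F):=\sum_{J\in\mathcal D_k}\mathbb E_\pi\operatorname{Var}_JF,$$

so that $v_0(F)=\operatorname{Var}_\pi F$.

The idea is to compare two rates of decay. For a smooth function, $v_k=O(4^{-k})$. For a nonconstant function of the braid class, $v_k$ cannot decay much faster than $2^{-\nu k}$. These are incompatible when $\nu<2$.

Let $m$ be the mean path of $\mathbb W_{1,y,z}$, which is affine. We call the boundary data $\kappa$-*regular* if $d(m(x))\ge\kappa$ for all $x\in[0,1]$.

LEMMA 4.1. *Let $s>\max(\nu,1/2)$ and $\kappa,K>0$. Let $\pi_n$ have $\kappa$-regular boundary data, and let $F_n\in\mathcal S$ satisfy, under $\pi_n$,*

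$$\mathcal I(F_n)\to0,\qquad v_k(F_n)\le K2^{-sk}\quad\text{for all }k\ge0.$$

*If $u,u'$ are independent with law $\pi_n$, then $F_n(u)-F_n(u')\to0$ in probability.*

We prove this lemma at the end of the section. From now on, fix $s$ with $\max(\nu,1/2)<s<2$.

PROPOSITION 4.2. *For each $\theta>0$ there is $C_\theta$ such that, for all boundary data and all $F\in\mathcal S$,*

$$\operatorname{Var}_\pi F\le C_\theta\,\mathcal I(F)+\theta\sup_{k\ge1}2^{sk}v_k(F).$$

PROOF. If not, there are measures $\pi_n$, all pinned or all free, and centered $F_n$ of variance $1$, with $\mathcal I(F_n)\to0$ and $v_k(F_n)\le K2^{-sk}$ for all $k\ge0$.

*Step* 1: *the $F_n^2$ are uniformly integrable.* Fix $k\ge1$. Let $X$ consist of the values of the path at the points $j2^{-k}$ other than the pinned ends, and $X'$ of its values at the points $(j+\frac12)2^{-k}$. Given $X$, the pieces of the path between these points are independent, and they lie over distinct members of $\mathcal D_k$. The Efron–Stein inequality gives $\|F_n-\mathbb E[F_n|X]\|^2\le v_k(F_n)$. The same holds for $X'$. Hence

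$$\big\|F_n-\mathbb E[\,\mathbb E[F_n|X']\mid X]\big\|\le2\sqrt{K2^{-sk}}.$$

Since $k$ is arbitrary, the claim follows from Lemma 3.2(b).

*Step* 2: *interior blocks.* Fix $k\ge2$ and put $\eta:=2^{-k-1}$. Let $J:=[\eta,1-\eta]$ in the pinned case and $J:=[\eta,1]$ in the free case. We show that

$$(4.1)\qquad \mathbb E\operatorname{Var}_JF_n\to0.$$

Condition on the path outside $J$ and rescale $J$ to $[0,1]$. This produces random boundary data and a random function $\tilde F_n\in\mathcal S$, with $\mathbb E\,\mathcal I(\tilde F_n)\to0$. Each level-$l$ block of $J$ lies in a member of $\mathcal D_{l-1}$, and each such member contains a bounded number of them. So, for $\max(\nu,1/2)<s'<s$,

$$\sup_n\mathbb E\sum_{l\ge0}2^{s'l}v_l(\tilde F_n)<\infty.$$

Next, the random data are $\kappa$-regular with probability tending to $1$ as $\kappa\to0$, uniformly in $n$. In the free case this is immediate from Lemma 3.2(a). In the pinned case, that lemma lets us replace $w_e(u(\eta))$ and $w_e(u(1-\eta))$ by independent Gaussian vectors $w,w'$ of fixed covariance. The line through them is at distance $|w\wedge w'|/|w-w'|$ from $0$. If this is at most $\kappa$, then $|w\wedge w'|\le2\kappa|w|$ or $|w\wedge w'|\le2\kappa|w'|$. Each of these events has probability $O(\kappa)$.

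By Markov's inequality, the hypotheses of Lemma 4.1, with exponent $s'$, therefore hold outside an event of arbitrarily small probability. It follows that $F_n(u)-F_n(u')\to0$ in probability, where $u'$ is obtained by resampling $u$ on $J$. Step 1 then gives (4.1).

*Step* 3. Apply (3.6) and Corollary 3.3 at the points $\eta,2\eta$. In the pinned case, apply them again to the reversed path on $[\eta,1]$, at the points $1-\eta,1-2\eta$. The intervals $[0,2\eta]$ and $[1-2\eta,1]$ belong to $\mathcal D_k$, so

$$1=\operatorname{Var}F_n\le C\big(v_k(F_n)+\mathbb E\operatorname{Var}_JF_n\big),$$

with $C$ independent of $k$. Letting $n\to\infty$ and then $k\to\infty$ gives a contradiction. $\square$

PROOF OF THEOREM 2.1. *Step* 1: *the unit interval.* Fix the boundary data and $F\in\mathcal S$. Replacing $u$ on $J$ by its value at the left endpoint of $J$ changes $F$ by at most $C_F|J|\operatorname{osc}_Ju$. Since $\pi$ has a bounded density with respect to $\mathbb W$, we get $\mathbb E\operatorname{Var}_JF\le C|J|^3$, with $C$ depending on $F$ and the data. Hence

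$$M:=\sup_{l\ge0}4^lv_l(F)<\infty.$$

Apply Proposition 4.2, after scaling, to the conditional law on $J\in\mathcal D_l$. This gives

$$\mathbb E\operatorname{Var}_JF\le C_\theta4^{-l}\,\mathbb E\int_J|\nabla F|^2dx+\theta\sum_{k\ge1}2^{sk}\sum_{J'\in\mathcal D_{l+k},\,J'\subset J}\mathbb E\operatorname{Var}_{J'}F.$$

Almost every point, and every $J'$, lies in at most two members of $\mathcal D_l$. Summing over $J$ and taking the supremum over $l$,

$$M\le2C_\theta\,\mathcal I(F)+2\theta M\sum_{k\ge1}2^{(s-2)k}.$$

Since $s<2$, a small choice of $\theta$ yields $\operatorname{Var}_\pi F\le M\le C\,\mathcal I(F)$, with $C$ independent of the boundary data.

*Step* 2: *long strings.* Let $\Gamma(L)$ be the supremum of $\tau$ over all lengths up to $L$ and all boundary data. The map (3.1) multiplies $\|\nabla F\|^2$ by at most $\cosh^4L$. So Step 1 and scaling give $\Gamma(L)<\infty$ for every $L$.

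Let $L$ be large and $L<L'\le3L/2$. Choose $k=\lfloor\sqrt L/3\rfloor$ disjoint intervals $[x_i,x_i']$ of length $\sqrt L$ inside $[L/2,L]$. Both $[0,x_i']$ and $[x_i,L']$ have length at most $L$. For a string of length $L'$, (3.6) and Proposition 2.4(b) give

$$(1-\rho^{\sqrt L-2})\operatorname{Var}_\mu F\le\Gamma(L)\Big(\mathcal E(F)+\frac12\mathbb E\int_{x_i}^{x_i'}|\nabla F|^2dx\Big).$$

Averaging over $i$, we find $\Gamma(3L/2)\le(1+CL^{-1/2})\Gamma(L)$. The product of these factors along a geometric sequence converges, so $\Gamma$ is bounded. $\square$

PROOF OF LEMMA 4.1. We may pass to subsequences, and assume that the $F_n$ are centered and the data are all pinned or all free. Write $u=m_n+\beta$. Let $\Omega$ be the space of continuous paths $\beta$ vanishing at the pinned ends, with the uniform norm and Wiener measure $\mathbb W$. By regularity, $V(m_n+\beta)$ is bounded when $\|\beta\|_\infty<\kappa/2$. Hence $\pi_n\le C\mathbb W$.

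*Step* 1: *the limiting potential.* For each pair $e$, the affine function $\omega_{n,e}:=w_e(m_n)$ has modulus at least $\kappa$. Let its modulus be smallest at $x_n\in[0,1]$. Along a subsequence, each $e$ falls under one of the following cases, and we associate with it a closed set $\mathcal Z_e\subset\Omega$.

*Case* I: $\omega_{n,e}\to\omega_e$ uniformly. Let $\mathcal Z_e$ be the set of $\beta$ such that $\omega_e+w_e(\beta)$ vanishes somewhere.

*Case* II: the slope tends to infinity, $x_n\to x_e\in(0,1)$ and $\omega_{n,e}(x_n)\to p_e\ne0$. The slope is then orthogonal to $\omega_{n,e}(x_n)$. Let $\mathcal Z_e$ be the hyperplane

$$\{\beta:\ (p_e+w_e(\beta(x_e)))\cdot p_e=0\}.$$

*Case* III: either $\min|\omega_{n,e}|\to\infty$, or the slope tends to infinity and $x_n$ tends to $0$ or $1$. In the second situation $\beta$ vanishes at the limit point, because a nonzero slope occurs only with pinned ends. Let $\mathcal Z_e:=\varnothing$.

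The open set $O:=\Omega\setminus\bigcup_e\mathcal Z_e$ has full measure. In each case, $|\omega_{n,e}+w_e(\beta)|$ is bounded below on $[0,1]$ for large $n$, locally uniformly in $\beta\in O$. In Cases II and III it tends to infinity for all but at most one $x$. So $V(m_n+\beta)$ is locally bounded on $O$ for large $n$, and it converges for a.e. $x$ to

$$V_\infty(\beta):=\frac{\nu^2}2\sum_{e\text{ in Case I}}|\omega_e+w_e(\beta)|^{-2}.$$

*Step* 2: *the limiting function.* On a small ball in $O$, we have $\pi_n\ge c\mathbb W$ for large $n$. Wiener measure conditioned on a convex set satisfies a Poincaré inequality for the $L^2$ gradient [2]. Since $\mathcal I(F_n)\to0$ and the variances are bounded, a subsequence of $F_n$ converges on this ball to a constant. By a diagonal argument, $F_n\to F$ in $\mathbb W$-probability, with $F$ locally constant on $O$. It remains to prove that $F$ is constant.

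Let $\mathbb W_J$ be the law of $(\beta,\beta')$, where $\beta$ has law $\mathbb W$ and $\beta'$ is obtained by resampling it on $J$ under $\mathbb W$. All normalizing constants are at most $1$, so Fatou's lemma gives

$$(4.2)\qquad \sum_{J\in\mathcal D_k}\int(F(\beta)-F(\beta'))^2\,e^{-\int_0^1V_\infty(\beta)-\int_JV_\infty(\beta')}\,d\mathbb W_J\le2K2^{-sk}.$$

Call $\beta^*$ *simple* if it belongs to exactly one $\mathcal Z_e$ and, in Case I, $\omega_e+w_e(\beta^*)$ has exactly one zero, lying in $(0,1)$. We show that a simple $\beta^*$ has a neighborhood $U$ such that $F$ is constant on $U\cap O$. Write $\ell:=2^{-k}$.

*Step* 3: *crossing a hyperplane.* In Case II, let $U$ be a small ball around $\beta^*$. Then $V_\infty$ is bounded on $U$, and $F$ takes values $f_+$ and $f_-$ on the two sides of $\mathcal Z_e$. Choose $J\in\mathcal D_k$ with $x_e$ in its middle half.

With probability at least $c\sqrt\ell$, the path $\beta$ lies in the ball of half the radius, is within $\sqrt\ell$ of $\mathcal Z_e$, and oscillates by at most $\sqrt\ell$ on $J$. Given this, $\beta'$ lies in $U$ on the other side with probability at least $c$. So (4.2) gives $\sqrt\ell\,(f_+-f_-)^2\le C\ell^s$, and $f_+=f_-$.

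*Step* 4: *crossing a collision.* In Case I, put $w:=\omega_e+w_e(\beta)$, and let $\beta^\perp$ be the component of $\beta$ in the kernel of $w_e$. Under $\mathbb W$, $w$ is a planar Brownian bridge or motion, independent of $\beta^\perp$. Let $w^*$ correspond to $\beta^*$.

Choose a small $r_0$, and an interval $I=[x_-,x_+]\subset(0,1)$ around the zero of $w^*$ on which $|w^*|<r_0/2$. Then choose $r>0$ with $2r<r_0$ and $2r<|w^*|$ outside the interior of $I$. Define $U$ by

$$\|\beta^\perp-\beta^{*\perp}\|_\infty<r,\qquad |w|<r_0\ \text{ on }I,\qquad |w-w^*|<r\ \text{ outside }(x_-,x_+).$$

For small $r_0$, the set $U$ meets no other $\mathcal Z_{e'}$, and $V_\infty$ is bounded on $U$ except for the term $\nu^2/(2|w|^2)$ on $I$. The components of $U\cap O$ are labeled by the number $j\in\mathbb Z$ of turns that $w$ makes around $0$ along $I$. Let $f_j$ be the corresponding values of $F$, and fix $j$.

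We need one estimate. Let $B$ be a planar Brownian motion started at $z$, with $\sqrt\ell\le|z|\le2\sqrt\ell$. Put $R:=|B|$ and $A_t:=\int_0^tR^{-2}$. Fix compact intervals $I_1\subset(0,r_0)$ and $I_2\subset\mathbb R$ with nonempty interiors, and let $\arg B$ be the continuous argument, started in $[0,1]$. For $|I|/3\le t\le|I|$ and large $k$,

$$(4.3)\qquad \mathbb E\Big[e^{-\nu^2A_t/2};\ \sup_{[0,t]}R<r_0,\ R_t\in I_1,\ \arg B_t\in I_2\Big]\ge c\,\ell^{\nu/2}k^{-1/2}.$$

Indeed, given $R$, the increment of $\arg B$ is centered Gaussian with variance $A_t$. On the event in (4.3), $A_t\ge t/r_0^2$, so the angular condition has conditional probability at least $cA_t^{-1/2}$. Next, the weight $(R_t/R_0)^\nu e^{-\nu^2A_t/2}$ turns $R$ into a Bessel process of dimension $2+2\nu$ ([18], Chapter XI, Section 1). For that process, the two radial conditions hold with probability at least $c$. By Itô's formula it also satisfies $\nu\,\mathbb EA_t=\mathbb E\log(R_t/R_0)\le Ck$. Markov's inequality now gives (4.3).

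Let $J=[x,x+\ell]\in\mathcal D_k$ lie in the middle third of $I$. In (4.2), restrict to pairs $\beta,\beta'\in U$ with the following properties.

- The points $w(x)$ and $w(x+\ell)$ lie in the sector $\{\sqrt\ell\le|z|\le2\sqrt\ell,\ 0\le\arg z\le1\}$.
- On $J$, both $w$ and $w'$ stay in $\{\sqrt\ell/2<|z|<3\sqrt\ell\}$, the first making no turn and the second one turn.
- The points $w(x_\pm)$ lie within $r/2$ of $w^*(x_\pm)$, and the turns on the two pieces of $I\setminus J$ are prescribed so that $\beta$ has label $j$.

Then $\beta'$ has label $j+1$. The two points of the sector range over an area of order $\ell$ each, and the transition density between them is of order $\ell^{-1}$. By scaling, the second condition costs a constant factor, including the weights on $J$. Each piece of $I\setminus J$ contributes the right-hand side of (4.3), the left piece after time reversal. The conditions outside $I$ and those on $\beta^\perp,\beta'^\perp$ cost a constant factor.

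So $J$ contributes at least $c\,\ell^{1+\nu}k^{-1}(f_j-f_{j+1})^2$ to (4.2). There are at least $c/\ell$ such intervals, whence

$$\ell^\nu k^{-1}(f_j-f_{j+1})^2\le C\ell^s.$$

Since $s>\nu$, we conclude that $f_j=f_{j+1}$.

*Step* 5: *general position.* Any two points of $O$ can be replaced, without changing the values of $F$, by polygonal paths on a common grid $(x_i)$ with at least three intervals. In the finite-dimensional space of these paths, $\bigcup_e\mathcal Z_e$ is covered by the hyperplanes of Case II and by the hypersurfaces $\{w(x_i)\wedge w(x_{i+1})=0\}$ of Case I.

These are defined by distinct irreducible polynomials. So their pairwise intersections, together with the sets $\{w(x_i)=0\}$, form an algebraic set of codimension at least $2$. Its complement is dense and path connected, and each of its points is in $O$ or is simple. Covering a connecting path by the neighborhoods found above shows that $F$ is constant. $\square$

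**5. Collisions and the proof of Theorem 2.3.** In this section $L,a,b$ are fixed, and constants may depend on them.

The density of $\mu$ with respect to $\gamma$ is bounded. It is also locally bounded below on the open set of noncolliding paths, which has full measure. Hence Hamza's condition holds and $\mathcal E$ is closable ([13], Chapter II). The domain of the closure contains $W^{1,2}(\gamma)$, the corresponding domain for $g=0$.

As state space we take the closure $\mathcal X$, in the Hölder norm of exponent $1/3$, of the smooth paths with the prescribed pinned values. The linear equation ($g=0$) has continuous paths in $\mathcal X$, so its form is quasi-regular. That form has the same core as $\mathcal E$ and dominates a multiple of it, so its compact nests are $\mathcal E$-nests. Thus $\mathcal E$ is quasi-regular and local, and it defines a conservative diffusion in $\mathcal X$ ([13], Chapters IV and V). All of this also applies to $\mu$ conditioned on a braid class.

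Let $\chi$ be a smooth function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set

$$\mathcal N(u):=\sum_e\int_0^L|w_e(u)|^{-4}dx,\qquad \chi_M:=\chi(\mathcal N/M),\qquad M\ge2.$$

The function $\mathcal N$ is lower semicontinuous on $\mathcal X$. By Hölder continuity, it is infinite exactly on the colliding paths.

LEMMA 5.1. *Let $\alpha:=\min(\nu,2)$.*

(a) *Let $G$ be a bounded function of noncolliding paths, locally Lipschitz for the uniform norm, with $\|\nabla G\|$ bounded on $\{\mathcal N\le2M\}$. Then $G\chi_M\in W^{1,2}(\gamma)$.*

(b) *We have $\mathcal E(\chi_M)\le CM^{2-\alpha}$ if $b\in\mathcal C$, and $\mathcal E(\chi_M)\le CM^{2-\alpha}\log M$ if $b=*$. The constant is uniform for $1\le g\le4$.*

(c) *If $g>1/4$, then $\mathbb E_\mu\int_0^L|\nabla V(u)|\,dx<\infty$.*

PROOF. Fix $e$, and put $w:=w_e(u)$ and $A_t:=\int_0^t|w|^{-2}$. Then $\mu\le Ce^{-\alpha^2A_L/2}\mathbb W$. Under this last measure, we bound the density of $w(x)$ at a point $z$ of small modulus $r$, on the event $\{\mathcal N\le2M\}$. The density is a product of two factors, obtained by running a planar Brownian motion from $z$ toward each end.

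Toward the end $0$, the motion must leave the disc of radius $r/2$ around $z$ within time $32Mr^4$. This has probability at most $C\min(1,(Mr^2)^5)$. It must then reach the circle of radius $|w_e(a)|/2$. Since $|w|^\alpha e^{-\alpha^2A/2}$ is a local martingale, this contributes at most $Cr^\alpha$. From that circle, the heat kernel to $w_e(a)$ is bounded.

Toward a pinned end $L$, the factor is at most $Cr^\alpha$ for the same reason. Toward a free end at distance $t$, it equals $\mathbb E(r/R_t)^\alpha$, where $R$ is a Bessel process of dimension $2+2\alpha$ started at $r$. This is at most $\min(1,Cr^\alpha t^{-\alpha/2})$.

After integration over $x$, the density is therefore at most

$$(5.1)\qquad Cr^{2\alpha}\min(1,(Mr^2)^5)\,\Lambda(r),$$

where $\Lambda=1$ in the pinned case and $\Lambda(r)=\log(1/r)$ in the free case. Now

$$\|\nabla\chi_M\|^2\le CM^{-2}\,\mathbf 1_{\{\mathcal N\le2M\}}\sum_e\int_0^L|w_e(u)|^{-10}dx.$$

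Integrating $r^{-10}$ against (5.1) and $r\,dr$ gives (b). Integrating $r^{-3}$, with $M=\infty$, gives (c).

The same computation with $\alpha=0$ shows that $\|\nabla\chi_M\|\in L^2(\gamma)$. Moreover, $\chi_M$ vanishes near every colliding path of $\mathcal X$. So $G\chi_M$ is locally Lipschitz along the eigenvectors of the covariance of $\gamma$, with a square-integrable gradient. Conditioning on finitely many of these coordinates gives (a). $\square$

The gradients of the functions $\chi_{2^k}$ have disjoint supports. If $\mathcal E(\chi_{2^k})\le\epsilon_k$, the convex combination $\psi$ of $\chi_{2^k}$, $k_0\le k\le k_1$, with weights proportional to $1/\epsilon_k$ therefore satisfies

$$(5.2)\qquad \mathcal E(\psi)\le\Big(\sum_{k=k_0}^{k_1}\epsilon_k^{-1}\Big)^{-1}.$$

For $g\ge4$ we can take $\epsilon_k=Ck$, and $\sum1/k$ diverges. We thus obtain such combinations $\psi_n$ with

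$$(5.3)\qquad 0\le\psi_n\le1,\qquad \psi_n\to1\ \text{ a.e.},\qquad \mathcal E(\psi_n)\to0.$$

PROOF OF THEOREM 2.3. (a) Let $m_\epsilon:=e^{-\int V_\epsilon}\gamma$, which decreases to $m:=e^{-\int V}\gamma$. The smooth equation is associated with the gradient form of $m_\epsilon$ on $W^{1,2}(\gamma)$ (see [1, 9]). Let $R^\epsilon_\theta$ be its resolvent. For bounded $F$,

$$\int\Big(\frac{F^2}\theta-FR^\epsilon_\theta F\Big)dm_\epsilon=\inf_{G\in W^{1,2}(\gamma)}\int\Big(\frac12\|\nabla G\|^2+\theta\Big(G-\frac F\theta\Big)^2\Big)dm_\epsilon.$$

As $\epsilon\downarrow0$, the right-hand side decreases to the same infimum for $m$. Since $W^{1,2}(\gamma)$ is a core for $\mathcal E$, the limit is the left-hand side computed with the resolvent of $P_t$. So the spectral measures of $F$ converge weakly, and $\int FP_t^\epsilon F\,dm_\epsilon\to\int FP_tF\,dm$ for all $t$. Polarization gives weak convergence of $P_t^\epsilon F$. Using the time $2t$ gives convergence of the norms, hence strong convergence.

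Now let $g>1/4$, let $h$ be a test function, and set $b_h(u):=\langle u,h''-h\rangle-\langle\nabla V(u),h\rangle$. Let $\mathcal B$ be either a braid class or the set of all noncolliding paths. For $\gamma$-a.e. $u$, consider

$$r\mapsto\mathbf 1_{\mathcal B}(u+rh)\exp\Big(-\int_0^LV(u+rh)\,dx\Big).$$

Lévy's modulus of continuity forces $\int V(u+rh)=\infty$ at every $r$ for which the path collides. By Fatou's lemma, the function is therefore continuous. It is $C^1$ where it is positive, and its derivative is locally integrable by Lemma 5.1(c). So it is absolutely continuous, and we may integrate by parts without boundary terms:

$$(5.4)\qquad \int_{\mathcal B}\partial_hF\,d\mu=-\int_{\mathcal B}F\,b_h\,d\mu,\qquad F\in\mathcal S.$$

Since $b_h\in L^1(\mu)$, formula (5.4) identifies the $L^1$-generator on cylinder functions built from test functions. The stationary diffusion of $\mu(\cdot|\mathcal B)$ thus solves the martingale problem for (1.1). By Lévy's characterization, as in [1], the processes

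$$\langle u_t-u_0,h\rangle-\frac12\int_0^tb_h(u_r)\,dr$$

are Brownian motions with covariances $t\langle h_1,h_2\rangle$. So this diffusion is a weak solution.

(b) Each function $1-\psi_n$ equals $1$ on an open set containing all colliding paths. By (5.3), these paths form a set of capacity zero, which the stationary diffusion never visits. The drift is locally Lipschitz on $\mathcal C$, so (1.1) has a unique strong solution up to the first collision. For $\mu$-a.e. initial condition this solution coincides with the diffusion. It is therefore global, and every solution with the same noise agrees with it.

(c) By Theorem 2.1, the stationary diffusion is ergodic. It therefore visits different braid classes and, being continuous, it collides. If $g>1/4$, choose a class $\mathcal B$ with probability $\mu(\mathcal B)$ and run the stationary diffusion of $\mu(\cdot|\mathcal B)$. By (5.4) this is a weak solution with marginal $\mu$. At each fixed time it is a.s. in its initial class. $\square$

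**6. Proof of Theorem 2.2.** Parts (a) and (c) follow quickly from Section 5. Let $\mathcal B$ be a braid class. By Lemma 5.1(a), $\mathbf 1_{\mathcal B}\psi$ belongs to the domain of $\mathcal E$ and has energy at most $\mathcal E(\psi)$. If $g\ge4$, then (5.3) shows that $\mathbf 1_{\mathcal B}$ is in the domain and has zero energy. This is (a).

If $1\le g<4$, fix $k_0$ such that $\mathcal B\cap\{\mathcal N\le2^{k_0}\}$ has positive measure. The variance of $\mathbf 1_{\mathcal B}\psi$ is then bounded below, uniformly in $g$ and $k_1$. Taking $\epsilon_k=C2^{(2-\nu)k}$ and $k_1$ large in (5.2) gives $\mathcal E(\psi)\le C(2-\nu)$. This is (c).

For (b), we follow the free end in a covering space. The map

$$\zeta(y):=\frac{y_2-y_1}{y_3-y_1}$$

sends $\mathcal C$ onto $\mathbb C\setminus\{0,1\}$, and it is surjective on fundamental groups. Pulling back the universal cover of $\mathbb C\setminus\{0,1\}$ gives a connected cover $\hat{\mathcal C}$ of $\mathcal C$. Its deck group is the free group $\mathbb F_2$.

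Let $\hat Q_t$ be the Feynman–Kac semigroup on $\hat{\mathcal C}$ with potential $V_+:=V+\frac12|y|^2$. Write $e^{-t\hat E_0}$ for its norm on $L^2(\hat{\mathcal C})$, and set

$$(6.1)\qquad \lambda:=\hat E_0-E_0.$$

Let $a^*:=(1,2,\dots,N)$, and let $K$ be a small ball centered at $a^*$.

LEMMA 6.1. *We have $\lambda>0$.*

PROOF. We follow the idea of [3]. If $\lambda\le0$, the ground state representation provides $f_n\in C_c^\infty(\hat{\mathcal C})$ with

$$\int f_n^2\phi_0^2=1,\qquad\int|\nabla f_n|^2\phi_0^2\to0.$$

Let $\bar f_n(y)$ be the $\ell^2$ norm of $f_n$ on the fiber over $y$. Then $|\nabla\bar f_n|^2$ is at most the sum of $|\nabla f_n|^2$ over the fiber. Since $E_0$ is simple and isolated, $\bar f_n\to1$ in $L^2(\phi_0^2dy)$, where $\phi_0$ is normalized in $L^2$.

Fix a lift $\hat K$ of $K$, and let $p_n(\sigma)$ be the average of $f_n$ over $\sigma\hat K$, for $\sigma\in\mathbb F_2$. The Poincaré inequality on these balls gives $\|p_n\|_{\ell^2}\to1$. For a generator $\omega$, apply it along a fixed chain of balls joining $\hat K$ to $\omega\hat K$, and along all translates of this chain. This gives

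$$\sum_\sigma|p_n(\sigma\omega)-p_n(\sigma)|^2\to0.$$

Such almost invariant unit vectors do not exist, because $\mathbb F_2$ is not amenable [12]. $\square$

PROOF OF THEOREM 2.2(b). *Step* 1: *the test function.* Let $\Sigma:=\mathbb C\setminus((-\infty,0]\cup[1,\infty))$, and fix one lift of $\Sigma$ to the universal cover. The copy of the segment $(0,1)$ inside this lift separates the cover into two components. Call the corresponding part of $\hat{\mathcal C}$ the *base sheet*. On it, define

$$f:=\frac1\pi\arg\frac{\zeta}{1-\zeta}=\frac1\pi\arg\frac{y_2-y_1}{y_3-y_2}\in(-1,1).$$

Extend $f$ continuously by $+1$ on the rest of one component and by $-1$ on the rest of the other. Then $|\nabla f|^2\le CV$ on the base sheet, and $\nabla f=0$ a.e. elsewhere.

Fix a lift $\hat a$ of $a$, and let $\hat u$ be the lift of $u$ started at $\hat a$. Put

$$F(u):=\int_{L-1}^Lf(\hat u(x))\,dx.$$

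By Lemma 5.1(a), $F\psi_n$ is in the domain of $\mathcal E$. Letting $n\to\infty$ and using (5.3), we obtain

$$(6.2)\qquad \tau\ge\frac{2\operatorname{Var}_\mu F}{\mathbb E_\mu\|\nabla F\|^2}.$$

*Step* 2: *the energy.* The kernel of $\hat Q_1$ is square integrable in each variable. So for a fixed starting point and $t\ge1$,

$$(6.3)\qquad |\hat Q_t\phi(\hat a)|\le Ce^{-\hat E_0t}\|\phi\|_{L^2}.$$

By the Markov property, $\mathbb E_\mu\|\nabla F\|^2=Z_L^{-1}\hat Q_{L-1}\phi(\hat a)$, where

$$\phi(\hat y):=\mathbb E_{\hat y}\Big[e^{-\int_0^1V_+(B)}\int_0^1|\nabla f(\hat B)|^2\Big].$$

At most one point of each fiber lies in the base sheet. Since $re^{-r}\le1$, the sum of $\phi$ over the fiber above $y$ is at most

$$C\,\mathbb E_y\Big[e^{-\int_0^1V_+(B)}\int_0^1V(B)\Big]\le C\,\mathbb E_y\Big[e^{-\frac12\int_0^1|B|^2}\Big]\le Ce^{-c|y|^2}.$$

Hence $\phi\in L^2(\hat{\mathcal C})$. As $Z_L\asymp e^{-E_0L}$, (6.3) yields $\mathbb E_\mu\|\nabla F\|^2\le Ce^{-\lambda L}$.

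*Step* 3: *the variance.* Notice that $\zeta(a^*)=1/2$. We take $K$ so small that $\zeta$ maps the ball $2K$, with the same center and twice the radius, into $\Sigma$. One lift of $2K$ lies in the base sheet, and $f$ is identically $1$ or $-1$ on each of the others. Let $K^\pm$ be the union of the lifts of $K$ on which $f=\pm1$, and let $\hat a^*$ be the lift of $a^*$ in the base sheet.

Complex conjugation lifts to an isometry of $\hat{\mathcal C}$ that fixes $\hat a^*$, preserves $V_+$ and exchanges $K^+$ and $K^-$. By (6.3) and Lemma 6.1, for large $t$,

$$\hat Q_t\mathbf 1_{K^\pm}(\hat a^*)=\tfrac12Q_t\mathbf 1_K(a^*)-O(e^{-\hat E_0t})\ge ce^{-E_0t}.$$

The parabolic Harnack inequality on a fixed compact connected region gives $\hat Q_{t+1}\mathbf 1_{K^\pm}(\hat a)\ge ce^{-E_0t}$. A path that is in $K^\pm$ at time $L-1$ stays above $2K$ until time $L$ with weight at least $c$, and then $F=\pm1$. Therefore $\mu(F=1)\ge c$ and $\mu(F=-1)\ge c$ for large $L$.

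So $\operatorname{Var}_\mu F\ge c$, and (6.2) gives $\tau\ge ce^{\lambda L}$. $\square$
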